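\documentclass[a4paper,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BR}{\mathbb{R}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\RU}{\mathrm{U}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\bs}{\backslash}

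\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Uniform Test Vectors for Local Periods on Spherical Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the quantitative test vector problem for Gan--Gross--Prasad periods of corank one over $p$-adic fields, with no hypothesis on the ramification. For odd $p$, every distinguished tempered representation has a unit test vector at the level given by its depth, whose local period is bounded below independently of the representation. The bound comes from an exact formula: one explicit test function has relative character $1$ on all distinguished tempered representations of depth at most $r$, and $0$ on all other tempered representations. With a bounded loss in the level, the lower bound holds for all $p$ and all strongly tempered spherical varieties with connected reductive stabilizer.
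\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Test vectors and $L$-values}
Formulas of Waldspurger and Ichino--Ikeda type write a central $L$-value as the square of a global period divided by a product of local periods. To use such a formula one needs a \emph{test vector} at each ramified place. This is a vector of controlled level whose local period is non-zero and, for analytic purposes, not too small.

For toric and trilinear periods on $\GL_2$, the study of test vectors was begun by Gross--Prasad \cite{GP91}. Deeper ramification was treated by Cai--Shu--Tian \cite{CST14}, File--Martin--Pitale \cite{FMP17}, Hu \cite{Hu17} and Hu--Nelson \cite{HN18}, among others. Lower bounds for local periods are an essential input to the subconvexity theorem of Michel--Venkatesh \cite{MV10}.

In higher rank, general linear groups have Kirillov models and newvectors \cite{JPSS81}. For orthogonal and unitary groups, Waldspurger \cite{Wal12a} and Beuzart-Plessis \cite{BP20} proved that the local period of a distinguished tempered representation is not identically zero, and Sakellaridis--Venkatesh \cite[Theorem 6.4.1]{SV17} proved this for a class of spherical varieties. These theorems bound neither the level of a test vector nor its period. The microlocal method of Nelson--Venkatesh \cite{NV21}, developed at finite places by Marshall \cite{Mar23} and Hu--Nelson \cite{HN23}, gives precise estimates. It requires the two representations to be in stable relative position, which excludes conductor dropping.

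\subsection{Test vectors for local periods}
Let $H\subset G$ be connected reductive groups over a finite extension $F$ of $\BQ_p$. For an irreducible smooth representation $\pi$ of $G$, put $m(\pi)=\dim\Hom_H(\pi,\BC)$, and call $\pi$ \emph{distinguished} if $m(\pi)\neq0$. We say that $\pi$ is \emph{$H$-integrable} if it is unitary and its matrix coefficients lie in $L^1(H)$. Its \emph{local period} is then the Hermitian form
\[\alpha_\pi(v,w)=\int_H\langle\pi(h)v,w\rangle\,dh .\]
For a compact open subgroup $K\subset G$, let $J_\pi(K)=\sum_u\alpha_\pi(u,u)$, where $u$ runs over an orthonormal basis of $\pi^K$. This is the relative character of $\pi$ at the idempotent of $K$. The pair $(G,H)$ is \emph{strongly tempered} if all tempered $\pi$ are $H$-integrable.

\begin{prob}[Quantitative test vector problem]\label{problem}
Let $\pi$ be distinguished and $H$-integrable.
\begin{enumerate}
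\item (Level) In terms of the depth of $\pi$, find a compact open subgroup $K$ such that $\alpha_\pi$ is non-zero on $\pi^K$.
\item (Size) Bound $|\alpha_\pi(v,v)|$ from below for some unit vector $v\in\pi^K$, uniformly in $\pi$.
\end{enumerate}
\end{prob}

The main examples are the \emph{Gan--Gross--Prasad pairs}
\[\SO_n\subset\SO_{n+1}\times\SO_n,\qquad \RU_n\subset\RU_{n+1}\times\RU_n,\qquad \GL_n\subset\GL_{n+1}\times\GL_n .\]
The quadratic and Hermitian spaces are arbitrary, and the quadratic extension may be ramified. These pairs are strongly tempered \cite{II10,Har14} and satisfy $m(\pi)\le1$ \cite{AGRS10,Wal12b}.

Let $\CB$ be the extended Bruhat--Tits building of the \emph{smaller} group $H$, and write $H_x$ for the stabilizer of $x\in\CB$. A point $x\in\CB$ and a real number $r\ge0$ determine a congruence subgroup $K_{x,r}\subset G$. For a Gan--Gross--Prasad pair with $p$ odd, it is the Moy--Prasad group $G_{x,r+}$. In Section \ref{cells} we cut $\CB$ into cells $\sigma$ on which $K_{x,r}$ is a constant group $K_\sigma$. Let $\Sigma_r$ be a set of representatives for the finitely many $H$-orbits of cells, and let $H_\sigma$ be the setwise stabilizer of $\sigma$.

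\begin{thm}[Theorem \ref{inversion} and Theorem \ref{level-ggp}]\label{main}
Let $(G,H)$ be a Gan--Gross--Prasad pair, with $p$ odd. Let $\pi$ be an irreducible smooth representation of $G$ of depth at most $r$.
\begin{enumerate}
\item Every non-zero $H$-invariant functional on $\pi$ is non-zero on $\pi^{K_{x,r}}$ for some $x\in\CB$.
\item If $\pi$ is $H$-integrable, for instance tempered, then
\begin{equation}\label{exact}
\sum_{\sigma\in\Sigma_r}(-1)^{\dim\sigma}\,\frac{J_\pi(K_\sigma)}{\Vol(H_\sigma)}=m(\pi).
\end{equation}
\item If $\pi$ is $H$-integrable and distinguished, there are $x\in\CB$ and a unit vector $v\in\pi^{K_{x,r}}$ with
\[|\alpha_\pi(v,v)|\ge\frac{\Vol(H_x)}{N}.\]
The constant $N$ depends only on $n$, and not on $F$, $r$ or $\pi$.
\end{enumerate}
\end{thm}

The level is optimal, since $\pi^{K_{x,r}}=0$ for all $x$ when $r$ is smaller than the depth. The lower bound is optimal up to the factor $N$, as the case of compact $H$ shows. As far as we know, no such bound was available for all tempered representations of orthogonal or unitary pairs of higher rank.

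A bounded loss in the level allows any $p$ and any spherical pair. Recall that $H\bs G$ is \emph{spherical} if a Borel subgroup has an open orbit on it over $\bar F$. Fix an embedding $G\subset\GL_d$ and let $K(j)$, $j\ge1$, be the principal congruence subgroups of $G$.

\begin{thm}\label{general}
Assume that $H\bs G$ is spherical. There are an integer $c\ge0$ and a real number $\varepsilon>0$ such that the following hold for every $j\ge1$ and every irreducible smooth $\pi$ with $\pi^{K(j)}\neq0$.
\begin{enumerate}
\item Every non-zero $H$-invariant functional on $\pi$ is non-zero on $\pi^{K(j+c)}$.
\item If $\pi$ is $H$-integrable, the restriction of $\alpha_\pi$ to $\pi^{K(j+c)}$ has rank $m(\pi)$, and all its non-zero eigenvalues have absolute value at least $\varepsilon$.
\end{enumerate}
\end{thm}

Formula \eqref{exact} lets one average over all representations of bounded depth with no local weight. Put
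\[\mu(r)=\sum_{\sigma\in\Sigma_r}(-1)^{\dim\sigma}\,\frac{\Vol_H(H\cap K_\sigma)}{\Vol_H(H_\sigma)\,\Vol_G(K_\sigma)} .\]

\begin{cor}\label{mass}
For a Gan--Gross--Prasad pair with $p$ odd, the set of distinguished tempered representations of depth at most $r$ has Plancherel measure $\mu(r)$.
\end{cor}

The global counterpart, Corollary \ref{moment}, is an exact first moment formula in the depth aspect for definite unitary groups of any rank. For $\GL_2$, exact averages of central values were found by Michel--Ramakrishnan \cite{MR12} and Feigon--Whitehouse \cite{FW09}.

\begin{remark}
Theorem \ref{main} reduces the choice of $x$ to at most $N$ possibilities, but does not say which one works. Given $x$, the best test vector is the one that represents the invariant functional on $\pi^{K_{x,r}}$. We do not treat non-reductive $H$, such as Bessel subgroups of higher corank.
\end{remark}

\subsection{Sketch of the proof}
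The proof has two independent parts.
\begin{itemize}
\item \emph{Inversion of the local period} (Section \ref{sec-inv}). Let $e_\sigma$ be the projection onto $\pi^{K_\sigma}$. If $v$ is fixed by some $K_{x,r}$, the sum $\sum(-1)^{\dim\sigma}e_\sigma v$ over the cells of $\CB$ telescopes to $v$. After an invariant functional is applied, each $H$-orbit of cells contributes a local period. Alternating sums of this kind over the building of $G$ are due to Meyer--Solleveld \cite{MS10} and Bezrukavnikov--Kazhdan--Varshavsky \cite{BKV16}, following Schneider--Stuhler \cite{SS97}. We sum over the building of $H$ instead.
\item \emph{Descent of the level} (Section \ref{sec-level}). A test vector whose level exceeds the depth gives an almost nilpotent element of the annihilator $\fh^\perp\subset\fg^*$. Howe \cite{How74} and Moy--Prasad \cite{MP94} lower the level of a vector by contracting such an element under $G$. For spherical pairs it can be contracted under $H$, which preserves the invariant functional.
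\end{itemize}

To see the first part at work, take $H=\GL_1\subset\GL_2\times\GL_1$ and $r=0$, with $\Vol(\CO_F^\times)=1$. Then $\CB=\BR$, and the cells are the integers and the open intervals between them. On the factor $\GL_2$, the group attached to $0$ is the first principal congruence subgroup. The group attached to $(0,1)$ is a pro-$p$ Iwahori subgroup. If $e_0v=v$, then
\[e_{(i-1,i)}v=e_iv,\qquad e_{(-i,1-i)}v=e_{-i}v\qquad(i\ge1).\]
Let $\ell$ be an invariant functional, and let $w_\sigma$ be the vector with $\ell\circ e_\sigma=\langle\cdot,w_\sigma\rangle$. We get
\[\ell(v)=\sum_{i\in\BZ}\ell(e_iv)-\sum_{i\in\BZ}\ell(e_{(i,i+1)}v)=\alpha_\pi(v,w_0)-\alpha_\pi(v,w_{(0,1)}).\]
So $\alpha_\pi$ cannot be small at this level, and taking a trace gives $J_\pi(K_0)-J_\pi(K_{(0,1)})=1$. For the Steinberg representation of $\GL_2$ and the trivial character of $\GL_1$, this reads $\frac{2q}{q-1}-\frac{q+1}{q-1}=1$, where $q$ is the size of the residue field.

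\section{Notation and conventions}
We use the following notation throughout.
\begin{itemize}
\item $F$ is a finite extension of $\BQ_p$, with integers $\CO_F$ and uniformizer $\varpi$. The absolute value with $|\varpi|=q^{-1}$ is extended to $\bar F$.
\item $\psi$ is a character of $F$ which is trivial on $\varpi\CO_F$ and non-trivial on $\CO_F$.
\item $H\subset G\subset\GL(\CV)$ are connected reductive groups, identified with their $F$-points. Their Lie algebras are $\fh\subset\fg\subset\End(\CV)$.
\item $e_K$ is the averaging operator of a compact open subgroup $K\subset G$. Inner products are linear in the first variable.
\end{itemize}

\subsection{Norms}
All norms on finite dimensional $p$-adic vector spaces are ultrametric. A basis $(v_i)$ \emph{splits} a norm if $|\sum t_iv_i|=\max|t_i||v_i|$. Any two norms have a common splitting basis \cite{GI63}. In particular the non-zero values of a norm form a closed discrete subset of $\BR_{>0}$.

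A norm on $\CV$ gives an operator norm $\|\cdot\|$ on $\End(\CV)$, hence on $\fg$. We write $\|\cdot\|$ also for the dual norm on $\fg^*$. For $\xi\neq0$ there is $X\in\fg$ with $\xi(X)=1$ and $\|X\|=\|\xi\|^{-1}$. So for the pairing $\psi(\xi(X))$ and every real $t$,
\begin{equation}\label{ann}
\{\|X\|\le q^{-t}\}^\perp=\{\|\xi\|<q^t\},\qquad \{\|X\|<q^{-t}\}^\perp=\{\|\xi\|\le q^t\}.
\end{equation}
For $r\ge0$ we have the compact open subgroup
\[K(\|\cdot\|,r)=\{g\in G:\|g-1\|<q^{-r}\}.\]

\subsection{The building of $H$}
The group $H$ acts properly and cocompactly on its extended building $\CB$. The apartment of a maximal split torus $S\subset H$ is an affine space under $X_*(S)\otimes\BR$, and any two points lie in an apartment \cite{BT72}.

The extended building of $\GL(\CV)$ is the space of norms on $\CV$ \cite{BT84}. By Landvogt \cite{Lan00}, there is an $H$-equivariant map from $\CB$ to this space which sends the apartment of each $S$ affinely into the apartment of a maximal split torus containing $S$. We fix such a map $x\mapsto|\cdot|_x$. Thus $|hv|_{hx}=|v|_x$, and
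\begin{equation}\label{toral}
\Big|\sum_\nu v_\nu\Big|_{x+\lambda}=\max_\nu q^{-\langle\nu,\lambda\rangle}|v_\nu|_x
\end{equation}
for $x$ in the apartment of $S$, $\lambda\in X_*(S)\otimes\BR$, and $v_\nu\in\CV$ of $S$-weight $\nu$. The same formula holds for the operator norms $\|\cdot\|_x$ on $\End(\CV)$. Put
\[K_{x,r}=K(\|\cdot\|_x,r),\qquad\text{so that}\qquad K_{hx,r}=hK_{x,r}h^{-1}\quad(h\in H).\]

By \eqref{toral}, the function $x\mapsto\log\|X\|_x$ is convex on segments and is Lipschitz uniformly in $X\neq0$. Since the values of $\|\cdot\|_x$ are discrete, for $(y,s)$ close enough to $(x,r)$ we have
\begin{equation}\label{semi}
\{\|X\|_x<q^{-r}\}\subset\{\|X\|_y<q^{-s}\}\subset\{\|X\|_x\le q^{-r}\}.
\end{equation}

\subsection{Cells}\label{cells}
Fix $r\ge0$ and a maximal split torus $S\subset H$ with apartment $\CA$. Consider the following hyperplanes in $\CA$:
\begin{enumerate}
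\item[(a)] the walls;
\item[(b)] $\{x:\|X\|_x=q^{-r}\}$, for $X\in\End(\CV)$ a weight vector of non-zero weight;
\item[(c)] $\{x:|v|_x=1\}$, for $v\in\CV$ a weight vector of non-zero weight.
\end{enumerate}
Choose a basis $(v_i)$ of weight vectors which splits all the norms $|\cdot|_x$, $x\in\CA$. Then the hyperplanes (b) and (c) are given by the non-constant conditions among
\begin{equation}\label{hyper}
\log_q|v_i|_x-\log_q|v_j|_x\in r+\BZ,\qquad \log_q|v_i|_x\in\BZ .
\end{equation}
The arrangement is locally finite and invariant under the normalizer of $S$. Its relatively open faces have diameter bounded independently of $r$, because the weights of $\CV$ span $X^*(S)\otimes\BR$.

A \emph{cell} is an $H$-translate of such a face. For $h\in H$, the set $\CA\cap h^{-1}\CA$ is a union of facets on which $h$ agrees with an element of the normalizer of $S$ \cite[7.4.8]{BT72}. Hence the cells partition $\CB$. The group $K_{x,r}$ is constant on a cell $\sigma$, as one sees from matrix entries in the basis $(v_i)$. We denote it by $K_\sigma$ and put $e_\sigma=e_{K_\sigma}$. The setwise stabilizer $H_\sigma$ is the stabilizer of the barycentre of $\sigma$, so it is compact and open.

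Let $D\subset\CA$ be the product of a closed alcove with a fundamental parallelepiped for the split centre of $H$. Every $H$-orbit in $\CB$ meets $D$. We choose a set $\Sigma_r$ of representatives for the orbits of cells among the cells meeting $D$. By \eqref{hyper}, the number of hyperplanes meeting $D$ is bounded independently of $r$. Also all $H_\sigma$, $\sigma\in\Sigma_r$, contain an open subgroup independent of $r$. Therefore
\begin{equation}\label{bounded}
\sup_r\,\#\Sigma_r<\infty,\qquad \sup_r\sum_{\sigma\in\Sigma_r}|c_\sigma|<\infty,\qquad\text{where }c_\sigma=\frac{(-1)^{\dim\sigma}}{\Vol(H_\sigma)} .
\end{equation}

\subsection{Gan--Gross--Prasad pairs}\label{ggp}
In this subsection $p$ is odd. Let $E$ be $F$ or a quadratic field extension of $F$, and let $V=W\oplus Ee$ with $\dim_EW=n\ge1$. There are two cases.
\begin{itemize}
\item In the \emph{linear case}, $E=F$, $G_V=\GL(V)$ and $G_W=\GL(W)$. Every norm is called \emph{admissible}. We put $\epsilon=1$.
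\item In the \emph{Hermitian case}, $V$ has a non-degenerate Hermitian form $(\cdot,\cdot)$, symmetric if $E=F$, and $W=e^\perp$. The groups $G_V$, $G_W$ are the identity components of the isometry groups. An $E$-norm is \emph{admissible} if it equals its dual $v\mapsto\sup_{u\ne0}|(v,u)|/|u|$. We put $\epsilon=|(e,e)|^{1/2}$.
\end{itemize}
Let $G=G_V\times G_W$ act on $\CV=V\oplus W$, and embed $H=G_W$ diagonally. A norm on $\CV$ is \emph{admissible} if it is the maximum of an admissible norm on $V$ and one on $W$. We say that $\pi$ has \emph{depth at most $r$} if it has a non-zero vector fixed by $K(\|\cdot\|,r)$ for some admissible norm on $\CV$. This agrees with the depth of Moy--Prasad (see \cite{Lem09}), but we use only the definition just given.

The building $\CB$ is the space of admissible norms on $W$ \cite{BT84,BT87}. We extend any norm on $W$ to $V$ by
\begin{equation}\label{extend}
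|w+te|=\max(|w|,\epsilon|t|).
\end{equation}
This attaches to each $x\in\CB$ an admissible norm on $\CV$ satisfying \eqref{toral}, and we use these norms to define $K_{x,r}$.

The roots of $S$ and its weights on $\CV$ have coefficients of absolute value at most $2$ in the standard basis of $X^*(S)$. So the variation of each weight on $D$ is bounded in terms of $n$. By \eqref{hyper}, so is the number of hyperplanes meeting $D$. Hence there is $N$ depending only on $n$ such that
\begin{equation}\label{N}
\#\Sigma_r\le N .
\end{equation}

We identify $\fg^*$ with $\fg$ by the form $\tr_E(TX)$, which takes values in $F$.

\begin{lem}\label{isometry}
For every admissible norm on $\CV$, this identification is an isometry.
\end{lem}
\begin{proof}
We have $|\tr_E(TX)|\le\|T\|\|X\|$. Let $0\ne T\in\fg$. A splitting basis provides $Y\in\End_E(V)\oplus\End_E(W)$ with $\tr_E(TY)=1$ and $\|Y\|=\|T\|^{-1}$. This settles the linear case. In the Hermitian case the adjoint $Y\mapsto Y^*$ is an isometry. So $X=(Y-Y^*)/2\in\fg$ has $\|X\|\le\|T\|^{-1}$ and $\tr_E(TX)=1$.
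\end{proof}

\section{Inversion of the local period}\label{sec-inv}
In this section $H\subset G$ is any pair of connected reductive groups. We fix $r\ge0$ and write $K_x=K_{x,r}$ and $e_x=e_{K_x}$.

\subsection{A telescoping sum}
Let $\pi$ be a smooth representation of $G$, let $x\in\CB$, and let $v\in\pi^{K_x}$.

\begin{lem}\label{left}
Let $y\in\CB$, $y\neq x$. Then $e_zv=e_yv$ for all $z$ on the segment $[x,y]$ close enough to $y$.
\end{lem}
\begin{proof}
Take an apartment through $x$ and $y$, with torus $S$, and write $y=x+\lambda$. Choose $\lambda_0\in X_*(S)$ with the same sign as $\lambda$ on each weight of $\End(\CV)$. Let $z\in[x,y]$ and $g\in K_z$. Gaussian elimination in a splitting basis of weight vectors gives $g=g_1g_2$ in $\GL(\CV)$ with $\|g_i-1\|_z<q^{-r}$. Here $g_1-1$ has only $\lambda_0$-weights $\ge0$, and $g_2-1$ has only $\lambda_0$-weights $<0$.

Both factors lie in $G$. Indeed $G$, being reductive, is the stabilizer of a vector $\omega$ in an algebraic representation of $\GL(\CV)$, and $\omega$ has $\lambda_0$-weight $0$. In the equality $g_2\omega-\omega=g_1^{-1}\omega-\omega$, the left side has negative weights and the right side has non-negative weights. So both sides vanish.

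By \eqref{toral}, $g_1\in K_y$ and $g_2\in K_z\cap K_x$. If $z$ is close to $y$, then $K_y\subset K_z$ by \eqref{semi}. Thus $K_z=K_y(K_z\cap K_x)$, and $e_zv=e_y\,e_{K_z\cap K_x}v=e_yv$.
\end{proof}

Let $\CP_x$ be the family of compact convex sets which contain $x$, lie in some apartment, and are unions of cells. It is closed under intersection. Every cell lies in a member of $\CP_x$: take an apartment containing $x$ and the cell, and a large polytope in it bounded by hyperplanes of type (c).

\begin{prop}\label{telescope}
If $Q$ is a non-empty finite union of members of $\CP_x$, then
\[\sum_{\sigma\subset Q}(-1)^{\dim\sigma}e_\sigma v=v .\]
\end{prop}
\begin{proof}
By inclusion--exclusion we may assume $Q\in\CP_x$. Let $\chi$ be the additive Euler characteristic of semialgebraic sets, so that $\chi(\sigma)=(-1)^{\dim\sigma}$. For $u\in\pi$ put
\[Z_u=\{y\in Q\setminus\{x\}:e_yv=u\}.\]
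These sets are semialgebraic, and only finitely many are non-empty. The sum in question is $v+\sum_u\chi(Z_u)u$.

Along a ray from $x$, the function $y\mapsto e_yv$ is piecewise constant, and it is left continuous by Lemma \ref{left}. So $Z_u$ meets the ray in a finite disjoint union of intervals $(a,b]$, each of Euler characteristic $0$. Thus all fibres of the radial projection from $Z_u$ to the unit sphere have $\chi=0$. A semialgebraic set admitting a semialgebraic map with this property has $\chi=0$ \cite[Chapter 4, \S2]{vdD98}.
\end{proof}

\subsection{The inversion formula}

\begin{defn}
The number $r$ \emph{detects} $\pi$ if every non-zero $\ell\in\Hom_H(\pi,\BC)$ is non-zero on $\pi^{K_{x,r}}$ for some $x\in\CB$.
\end{defn}

By invariance of $\ell$, we may take $x$ in a cell of $\Sigma_r$. So if $\pi$ is irreducible and detected by $r$, then $m(\pi)$ is finite, by admissibility. If $\pi$ is also unitary, let $w_\sigma(\ell)\in\pi^{K_\sigma}$ be the vector with $\ell\circ e_\sigma=\langle\cdot,w_\sigma(\ell)\rangle$.

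\begin{thm}\label{inversion}
Let $\pi$ be irreducible and $H$-integrable, and assume that $r$ detects $\pi$.
\begin{enumerate}
\item For all $\ell\in\Hom_H(\pi,\BC)$ and $v\in\pi$,
\[\ell(v)=\sum_{\sigma\in\Sigma_r}c_\sigma\,\alpha_\pi(v,w_\sigma(\ell)).\]
\item We have $\sum_{\sigma\in\Sigma_r}c_\sigma J_\pi(K_\sigma)=m(\pi)$.
\item If $m(\pi)\neq0$, there are $\sigma\in\Sigma_r$ and a unit vector $v\in\pi^{K_\sigma}$ with $|\alpha_\pi(v,v)|\ge\Vol(H_\sigma)/\#\Sigma_r$.
\item Let $K$ be an open subgroup of $\bigcap_{\sigma\in\Sigma_r}K_\sigma$. Then $\alpha_\pi$ has rank $m(\pi)$ on $\pi^K$, and its non-zero eigenvalues there have absolute value at least $(\sum_{\sigma\in\Sigma_r}|c_\sigma|)^{-1}$.
\end{enumerate}
\end{thm}
\begin{proof}
(1) For $\sigma\in\Sigma_r$ and $h\in H$, invariance of $\ell$ gives
\[\ell(e_{h^{-1}\sigma}v)=\ell(e_\sigma\pi(h)v)=\langle\pi(h)v,w_\sigma(\ell)\rangle .\]
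Sum over $h\in H_\sigma\bs H$ and over $\sigma$. Since $\pi$ is $H$-integrable, we obtain an absolutely convergent sum over all cells $\tau$ of $\CB$:
\[\sum_\tau(-1)^{\dim\tau}\ell(e_\tau v)=\sum_{\sigma\in\Sigma_r}c_\sigma\,\alpha_\pi(v,w_\sigma(\ell)).\]
Suppose $v\in\pi^{K_x}$. Exhaust $\CB$ by finite unions of members of $\CP_x$. By Proposition \ref{telescope} each partial sum on the left is $\ell(v)$, so (1) holds for $v$. The difference of the two sides of (1) is therefore an invariant functional which vanishes on every $\pi^{K_x}$. It is zero because $r$ detects $\pi$.

(2) Let $(u_i)$ be an orthonormal basis of $\pi^{K_\sigma}$. The endomorphism
\[A_\sigma:\ \ell\longmapsto\alpha_\pi(\cdot,w_\sigma(\ell))=\sum_i\ell(u_i)\,\alpha_\pi(\cdot,u_i)\]
of $\Hom_H(\pi,\BC)$ has trace $\sum_i\alpha_\pi(u_i,u_i)=J_\pi(K_\sigma)$. By (1), $\sum c_\sigma A_\sigma$ is the identity. Now take traces.

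(3) Let $a_\sigma$ be the maximum of $|\alpha_\pi(v,v)|$ on the unit ball of $\pi^{K_\sigma}$. Each $\alpha_\pi(\cdot,w)$ is an invariant functional, so $\alpha_\pi$ has rank at most $m(\pi)$. Hence $|J_\pi(K_\sigma)|\le m(\pi)a_\sigma$. Then (2) gives $\sum_\sigma a_\sigma/\Vol(H_\sigma)\ge1$.

(4) By (1), every invariant functional is $\alpha_\pi(\cdot,w)$ for some $w\in\pi^K$. An invariant functional is determined by its restriction to $\pi^K$, so the rank is $m(\pi)$. Let $w\in\pi^K$ be a unit eigenvector with eigenvalue $\theta\in\BR^\times$, and put $\ell=\theta^{-1}\alpha_\pi(\cdot,w)$. Then $\ell=\langle\cdot,w\rangle$ on $\pi^K$, so $w_\sigma(\ell)=e_\sigma w$. Taking $v=w$ in (1) gives
\[1=\theta\sum_{\sigma\in\Sigma_r}c_\sigma\langle w,e_\sigma w\rangle .\]
Since $0\le\langle w,e_\sigma w\rangle\le1$, the bound on $|\theta|$ follows.
\end{proof}

\section{Descent of the level}\label{sec-level}
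It remains to show that a small $r$ detects $\pi$. Neither unitarity nor integrability is needed for this.

\subsection{Characters of congruence subgroups}
We use a map $\be$ from small elements of $\fg$ to $G$, and a constant $s_0$.
\begin{itemize}
\item For a general pair, $\be=\exp$ and $q^{s_0}=|p|^{-2}$.
\item For the pairs of Section \ref{ggp}, $\be(X)=(1+X/2)(1-X/2)^{-1}$ and $s_0=0$.
\end{itemize}
For any norm on $\CV$, the map $\be$ is a bijection from $\{X\in\fg:\|X\|<q^{-s_0}\}$ onto $K(\|\cdot\|,s_0)$. It commutes with conjugation, sends elements of $\fh$ into $H$, and satisfies
\begin{equation}\label{exp}
\|\be(X)-1-X\|\le q^{s_0}\|X\|^2,\qquad \|\be(X)-1\|=\|X\| .
\end{equation}

\begin{lem}\label{frequency}
Let $\pi$ be irreducible, with a non-zero vector fixed by $K'=K(\|\cdot\|',r)$ for some norm on $\CV$ and some $r\ge s_0$. Let $x\in\CB$, and let $s\ge t>s_0$ with $2t>s+s_0$. Suppose that $\ell\in\Hom_H(\pi,\BC)$ is non-zero on $\pi^{K_{x,s}}$. Then there are $v\in\pi$ and $\xi\in\fh^\perp$ such that
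\begin{enumerate}
\item $\ell(v)\ne0$ and $\|\xi\|_x\le q^s$;
\item $\pi(\be(X))v=\psi(\xi(X))v$ for all $X\in\fg$ with $\|X\|_x\le q^{-t}$;
\item $\xi=\xi_1+\xi_2$, where $\|\xi_1\|_x<q^t$ and $\|\Ad^*(g)\xi_2\|'\le q^r$ for some $g\in G$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L=\{X\in\fg:\|X\|_x\le q^{-t}\}$ and $L_+=\{X\in\fg:\|X\|_x<q^{-s}\}$. By \eqref{exp} and the inequality $2t>s+s_0$, the map $\be$ induces an isomorphism of finite abelian groups $L/L_+\cong\be(L)/K_{x,s}$. Choose an eigenvector $v\in\pi^{K_{x,s}}$ for this group with $\ell(v)\neq0$.

Since $\ell$ is invariant, the eigencharacter is trivial on $L\cap\fh$. It therefore extends to a character of $\fg$ trivial on $\fh$, which is $\psi\circ\xi$ for some $\xi\in\fh^\perp$. It is trivial on $L_+$, so $\|\xi\|_x\le q^s$ by \eqref{ann}. This proves (1) and (2).

By irreducibility, $v$ is a sum of vectors fixed by conjugates $g^{-1}K'g$. One of them has non-zero projection to the eigenspace of $v$. So the eigencharacter is trivial on $\be(L)\cap g^{-1}K'g$ for some $g$. Thus $\xi$ annihilates the intersection of $L$ with the lattice $\{X:\|\Ad(g)X\|'<q^{-r}\}$. The annihilator of an intersection of two lattices is the sum of their annihilators, so (3) follows from \eqref{ann}.
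\end{proof}

\subsection{Spherical pairs}
Choose homogeneous generators $f_i$ of $F[\fg^*]^G$, of degrees $d_i>0$, and put $R(\xi)=\max_i|f_i(\xi)|^{1/d_i}$. The next lemma is a consequence of Knop's work on moment maps \cite{Kno90}. We include a short proof.

\begin{lem}\label{null}
Assume that $H\bs G$ is spherical. If $\xi\in\fh^\perp$ and $R(\xi)=0$, then $0$ lies in the closure of $\Ad^*(H)\xi$ for the $p$-adic topology.
\end{lem}
\begin{proof}
Over $\bar F$, the nilpotent element $\xi$ annihilates the Lie algebra $\fb$ of a Borel subgroup $B$. Let $\Phi:T^*(H\bs G)\to\fg^*$ be the moment map. The set $Z=\Phi^{-1}(\fb^\perp)$ contains the covector $\xi$ at the base point. It is the union of the conormal bundles of the $B$-orbits, which are finite in number \cite{Bri86}. So its irreducible components are conic and Lagrangian.

Let $f\in\bar F[\fh^\perp]^H=\bar F[T^*(H\bs G)]^G$ be homogeneous of positive degree. Its Hamiltonian vector field kills the components of $\Phi$. In characteristic $0$, a derivation that preserves an ideal preserves its minimal primes, so this field is tangent to each component of $Z$. As the component is Lagrangian, $f$ is constant on it. As it is conic, the constant is $0$. Hence $f(\xi)=0$.

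Thus $0$ lies in the Zariski closure of the $H$-orbit of $\xi$. Since $F$ is perfect, Kempf's theorem \cite{Kem78} gives a cocharacter $\lambda$ of $H$, defined over $F$, with $\Ad^*(\lambda(z))\xi\to0$ as $z\to0$.
\end{proof}

\begin{prop}\label{level-general}
Assume that $H\bs G$ is spherical, and fix $o\in\CB$. There is $c_1$ with the following property. If $\pi$ is irreducible and $\pi^{K_{o,r}}\ne0$, then every non-zero $\ell\in\Hom_H(\pi,\BC)$ is non-zero on $\pi^{K_{o,r+c_1}}$.
\end{prop}
\begin{proof}
Write $\|\cdot\|=\|\cdot\|_o$ and choose $C$ with $R\le C\|\cdot\|$. Let $\Omega$ be the closed unit ball of $\fh^\perp$. By Lemma \ref{null} and compactness, there is a finite set $\Theta\subset H$ such that the open subset
\[\Omega'=\{\eta\in\Omega:\|\Ad^*(h)\eta\|\le q^{-1}\text{ for some }h\in\Theta\}\]
contains all zeros of $R$ in $\Omega$. Since $\Omega\setminus\Omega'$ is compact, there is $\delta>0$ such that
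\[R(\eta-\eta_1)\ge\delta\qquad\text{for }\eta\in\Omega\setminus\Omega',\ \eta_1\in\fg^*,\ \|\eta_1\|\le\delta .\]
Choose an integer $a\ge1$ with $\max(1,C)q^{-a}<\delta$ and $\|\Ad(h)^{-1}X\|\le q^{a-1}\|X\|$ for all $h\in\Theta$, $X\in\fg$. These choices do not depend on $\pi$.

At the cost of adding $s_0$ to $c_1$, assume $r\ge s_0$. Suppose that $\ell$ is non-zero on $\pi^{K_{o,s}}$ for an integer $s\ge r+2a+1$. Apply Lemma \ref{frequency} with $x=o$, $\|\cdot\|'=\|\cdot\|$ and $t=s-a$. Then
\[\varpi^s\xi\in\Omega,\qquad \|\varpi^s\xi_1\|<\delta,\qquad R(\varpi^s\xi_2)\le Cq^{r-s}<\delta .\]
Hence $\varpi^s\xi\in\Omega'$, so $\|\Ad^*(h)\xi\|\le q^{s-1}$ for some $h\in\Theta$. If $\|X\|<q^{1-s}$, then $\|\Ad(h)^{-1}X\|\le q^{-t}$, and
\[\pi(\be(X))\pi(h)v=\psi\big((\Ad^*(h)\xi)(X)\big)\,\pi(h)v=\pi(h)v .\]
So $\pi(h)v$ is fixed by $K_{o,s-1}$, and $\ell(\pi(h)v)=\ell(v)\ne0$. Starting from a large $s$ and repeating, we reach some $s<r+2a+1$.
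\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Take $\CV=F^d$. All norms on $\CV$ are equivalent, so the filtrations $K(j)$ and $K_{o,j}$ are contained in each other after a bounded shift. By Proposition \ref{level-general} there is $c_2$ such that every non-zero invariant functional is non-zero on $\pi^{K_{o,r}}$, where $r=j+c_2$. In particular $r$ detects $\pi$. The cells of $\Sigma_r$ lie in a bounded set independent of $r$. So there is $c$, independent of $j$, such that $K(j+c)$ is contained in $K_{o,r}$ and in all $K_\sigma$, $\sigma\in\Sigma_r$. This proves (1). Part (2) follows from Theorem \ref{inversion}(4) and \eqref{bounded}.
\end{proof}

\subsection{Gan--Gross--Prasad pairs}
We now work in the setting of Section \ref{ggp}. The loss $c_1$ is removed by moving the point $x$ a short distance in $\CB$, in place of translating by $H$.

Let $\fg_V$ be the Lie algebra of $G_V$. For $T\in\fg_V$, let $T_W\in\End_E(W)$ be its compression to $W$ along $Ee$. Under the trace form,
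\[\fh^\perp=\{(T,-T_W):T\in\fg_V\}.\]

\begin{lem}\label{small}
Let $T\in\fg_V$. Suppose that all eigenvalues of $T$ and $T_W$ have absolute value less than $\rho$. Then there is $y\in\CB$ with $\|(T,-T_W)\|_y\le\rho$.
\end{lem}
\begin{proof}
Put $A=T_W$. Write $Tw=Aw+\gamma(w)e$ for $w\in W$, and $Te=b+de$ with $b\in W$. As power series in $z$,
\[\frac{\det(1-zT)}{\det(1-zA)}=1-dz-\sum_{i\ge0}\gamma(A^ib)z^{i+2}.\]
The coefficient of $z^i$ on the left has absolute value at most $\rho^i$. So $|d|\le\rho$ and $|\gamma(A^ib)|\le\rho^{i+2}$. Take any $E$-norm $|\cdot|_0$ on $W$ and define
\[|w|_1=\sup_{i\ge0}\ \rho^{-i}\max\big(\epsilon\rho^{-1}|\gamma(A^iw)|,\ \delta|A^iw|_0\big),\qquad \delta>0 .\]
The supremum is finite by the hypothesis on $A$. For small $\delta$ this norm satisfies
\[|Aw|_1\le\rho|w|_1,\qquad \epsilon|\gamma(w)|\le\rho|w|_1,\qquad |b|_1\le\rho\epsilon .\]
Hence $T$ has operator norm at most $\rho$ for its extension \eqref{extend} to $V$. For any such extension, $\|T_W\|\le\|T\|$. This settles the linear case.

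In the Hermitian case let $|\cdot|_2$ be the dual of $|\cdot|_1$. Their extensions to $V$ are dual, and $T^*=-T$. So $T$ has norm at most $\rho$ for both. Let $y$ be the midpoint of $|\cdot|_1$ and $|\cdot|_2$ in the space of norms on $W$: on a common splitting basis, it takes the geometric mean of their values. Duality preserves midpoints and exchanges the two ends, so $y$ is admissible. Comparing matrix entries in this basis together with $e$ gives $\|T\|_y\le\rho$.
\end{proof}

\begin{thm}\label{level-ggp}
Let $(G,H)$ be a Gan--Gross--Prasad pair with $p$ odd. If $\pi$ is irreducible of depth at most $r$, then $r$ detects $\pi$.
\end{thm}
\begin{proof}
Let $0\neq\ell\in\Hom_H(\pi,\BC)$. Let $s$ be the infimum of the numbers $s'\ge r$ such that $\ell$ is non-zero on $\pi^{K_{x',s'}}$ for some $x'\in\CB$. The infimum is attained. Indeed, we may take $x'$ in the compact set $D$, and so choose a sequence of such pairs $(x',s')$ converging to some $(x,s)$. By \eqref{semi}, eventually $K_{x,s}\subset K_{x',s'}$, so $\ell$ is non-zero on $\pi^{K_{x,s}}$.

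Suppose that $s>r$. Apply Lemma \ref{frequency} with $t=s$ and an admissible norm $\|\cdot\|'$ given by the definition of depth. By Lemma \ref{isometry} we may regard $\xi$, $\xi_1$, $\xi_2$ as endomorphisms of $\CV$, and all their norms as operator norms. From $\|\xi\|_x\le q^s$ and $\|\xi_1\|_x<q^s$ we get
\[\|\xi^k-\xi_2^k\|_x<q^{sk}\qquad(k\ge1).\]
The eigenvalues of $\xi_2$ have absolute value at most $q^r<q^s$, so $\|\xi_2^k\|_x<q^{sk}$ for large $k$. Then $\|\xi^k\|_x<q^{sk}$. Hence all eigenvalues of $\xi$ have absolute value less than $q^{s_1}$, for some $s_1$ with $r<s_1<s$.

Since $\xi\in\fh^\perp$, Lemma \ref{small} gives $y\in\CB$ with $\|\xi\|_y\le q^{s_1}$. For $0<\tau<1$ put
\[x_\tau=(1-\tau)x+\tau y,\qquad s_\tau=(1-\tau)s+\tau s_1 .\]
By convexity, $\|\xi\|_{x_\tau}\le q^{s_\tau}$. Take $\tau$ small, and let $X\in\fg$ with $\|X\|_{x_\tau}<q^{-s_\tau}$. Then $\|X\|_x\le q^{-s}$ by \eqref{semi}, and $|\xi(X)|<1$. So $\be(X)$ fixes $v$, by Lemma \ref{frequency}(2). Thus $\ell$ is non-zero on $\pi^{K_{x_\tau,s_\tau}}$ with $r<s_\tau<s$. This contradicts the definition of $s$. Hence $s=r$.
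\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) is Theorem \ref{level-ggp}. Parts (2) and (3) now follow from Theorem \ref{inversion}(2),(3) and \eqref{N}, with $x$ the barycentre of $\sigma$.
\end{proof}

\section{Exact averages}
Let $(G,H)$ be a Gan--Gross--Prasad pair with $p$ odd. For tempered $\pi$ and $f\in C_c^\infty(G)$, put $J_\pi(f)=\sum_u\alpha_\pi(\pi(f)u,u)$. The sum is over an orthonormal basis of $\pi^K$, where $f$ is bi-invariant under $K$. Define
\[f_r=\sum_{\sigma\in\Sigma_r}c_\sigma\,\frac{\mathbf 1_{K_\sigma}}{\Vol_G(K_\sigma)},\qquad\text{so that}\qquad\int_Hf_r(h)\,dh=\mu(r).\]
If $\pi$ does not have depth at most $r$, then $\pi(f_r)=0$. So Theorem \ref{main} gives
\begin{equation}\label{indicator}
J_\pi(f_r)=\begin{cases}1&\text{if $\pi$ is distinguished and has depth at most $r$,}\\0&\text{otherwise.}\end{cases}
\end{equation}

\begin{proof}[Proof of Corollary \ref{mass}]
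For a compact open subgroup $K\subset G$, the Plancherel formula \cite{Wal03} gives
\[\frac{\mathbf 1_K(h)}{\Vol_G(K)}=\int\tr\big(e_K\pi(h)e_K\big)\,d\pi .\]
By \cite{CHH88} the integrand is $O_K(\dim\pi^K\cdot\Xi(h))$, where $\Xi$ is Harish-Chandra's function. The function $\Xi$ is a tempered matrix coefficient, so it lies in $L^1(H)$. Also $\int\dim\pi^K\,d\pi$ is finite. We may therefore integrate over $H$ and exchange the integrals. This gives $\int_Hf_r=\int J_\pi(f_r)\,d\pi$, and we conclude by \eqref{indicator}.
\end{proof}

We turn to the global statement. Let $k'/k$ be a CM extension of a totally real field, and let $\BA$ be the ad\`eles of $k$. Let $W\subset V$ be totally definite Hermitian spaces of dimensions $n$ and $n+1$. Put $G=\RU(V)\times\RU(W)$, $H=\RU(W)$ and $[H]=H(k)\bs H(\BA)$. Fix product Haar measures, and an orthogonal decomposition of the automorphic forms on $G$ into irreducible representations $\pi$. Put
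\[P(\varphi)=\int_{[H]}\varphi(h)\,dh,\qquad I_\pi(f)=\sum_\varphi P(\pi(f)\varphi)\overline{P(\varphi)},\]
where $\varphi$ runs over an orthonormal basis of $\pi$.

Fix a finite place $\fp\nmid2$, and a function $f^\fp\in C_c^\infty(G(\BA^\fp))$ which is finite under the compact group $G(k\otimes\BR)$. Assume that every $\pi$ with $\pi^\fp(f^\fp)\neq0$ is tempered at $\fp$. If such a $\pi_\fp$ is distinguished, then $\alpha_{\pi_\fp}\ne0$ by \eqref{indicator}. Multiplicity one then gives a unique number $\CL(\pi)$ with
\[I_\pi(f_\fp\otimes f^\fp)=\CL(\pi)\,J_{\pi_\fp}(f_\fp)\qquad\text{for all }f_\fp .\]
For all other $\pi$ the left side vanishes, and we put $\CL(\pi)=0$. Where the Ichino--Ikeda formula \cite{BLZZ21,BCZ22} applies, it writes $\CL(\pi)$ as an explicit constant times a ratio of partial $L$-values $L^S(\frac12,\pi)/L^S(1,\pi,\Ad)$, times the local relative characters of $f^\fp$ at the places of $S\setminus\{\fp\}$.

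\begin{cor}\label{moment}
For all sufficiently large $r$,
\[\sum_{\pi:\ \mathrm{depth}(\pi_\fp)\le r}\CL(\pi)=\mu(r)\,\Vol([H])\int_{H(\BA^\fp)}f^\fp(h)\,dh .\]
\end{cor}
\begin{proof}
Let $f=f_r\otimes f^\fp$. By \eqref{indicator}, the left side is the finite sum
\[\sum_\pi I_\pi(f)=\int_{[H]\times[H]}\ \sum_{\gamma\in G(k)}f(h_1^{-1}\gamma h_2)\,dh_1\,dh_2 .\]
Suppose that $\gamma=(\gamma_1,\gamma_2)$ contributes. The characteristic polynomial of $\gamma_1\gamma_2^{-1}-1$ on $V$ is invariant under $H\times H$. Its non-leading coefficients lie in $k'$. They are confined to a fixed compact set away from $\fp$, and have absolute value less than $q^{-r}$ above $\fp$. For large $r$ they vanish, by the product formula. Then $\gamma_1\gamma_2^{-1}$ is unipotent, and it is trivial because $V$ is definite. So only $\gamma\in H(k)$ contribute, and the integral equals $\Vol([H])\int_{H(\BA)}f$.
\end{proof}

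\end{document}
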